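\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{A Sharp Threshold for Random Faces of the Cone of Nonnegative Polynomials}
\author{Claude}
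\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many random real zeros can be prescribed for a nonnegative form of fixed degree $2d\ge4$ in $n\to\infty$ variables. There is a sharp threshold at $\frac{\alpha_d}{n}\binom{n+2d-1}{2d}$ points, where $\alpha_d=1/(1+E_0^2)$ and $E_0$ is the ground state energy of the spherical $2d$-spin glass. Below the threshold, the face of the nonnegative cone defined by the points is full-dimensional in the symbolic square of their ideal. Above it, the face is zero. Thus nonnegative forms admit on the order of $n^{2d-1}$ random zeros, whereas sums of squares and Hilbert's perturbation method stop at order $n^d$. Dually, we find the threshold for a random atomic measure to be determined by its moments of degree $2d$.
\end{abstract}
\maketitle

\section{Introduction}

Write $H_{n,2d}$ for the space of real forms of degree $2d$ in $n$ variables, and $\Sigma_{n,2d}\subset P_{n,2d}\subset H_{n,2d}$ for the cones of sums of squares and of nonnegative forms. A finite set $\Gamma\subset\mathbb{RP}^{n-1}$ defines the exposed faces
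$$P_{n,2d}(\Gamma)=\{p\in P_{n,2d}\mid p|_\Gamma=0\},\qquad \Sigma_{n,2d}(\Gamma)=\Sigma_{n,2d}\cap P_{n,2d}(\Gamma),$$
and all exposed faces of $P_{n,2d}$ arise in this way. A nonnegative form is singular at its zeros, so $P_{n,2d}(\Gamma)$ lies in $I^{(2)}_{2d}(\Gamma)$, the degree $2d$ part of the symbolic square of the ideal of $\Gamma$.

Blekherman, Iliman and Kubitzke \cite{BIK} asked when this inclusion is full-dimensional. They proved that it is so for generic $\Gamma$ with $|\Gamma|\le\binom{n+d-1}{d}-n$, and deduced that $P_{n,2d}(\Gamma)$ and $\Sigma_{n,2d}(\Gamma)$ often have different dimensions. The theory was extended to other varieties in \cite{BIJV}. The argument goes back to Hilbert (see \cite{Rez}): one perturbs a sum of squares that vanishes on $\Gamma$. It cannot reach $\binom{n+d-1}{d}\sim n^d/d!$ generic points, because then no such sum of squares is left.

Algebra allows far more. By the Alexander--Hirschowitz theorem \cite{AH}, apart from a few exceptions, $I^{(2)}_{2d}(\Gamma)$ has codimension $n|\Gamma|$ for generic $\Gamma$ until $|\Gamma|$ reaches $\frac1n\dim H_{n,2d}\sim n^{2d-1}/(2d)!$. In this range the face is governed by inequalities, so it may depend on the position of a generic set. It is natural to ask what happens for most sets.

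\begin{question}
Let $\Gamma$ consist of $m$ independent uniform points of $\mathbb{RP}^{n-1}$. What is the dimension of $P_{n,2d}(\Gamma)$? In particular, for which $m$ is this face nonzero?
\end{question}

We answer this in every fixed degree. Put
\begin{equation}\label{eq:E0}
E_0^2=\inf_{w>1}\frac{(w+2d-1)\log w}{w-1},\qquad \alpha_d=\frac1{1+E_0^2}.
\end{equation}
The number $E_0>0$ is the ground state energy of the spherical pure $2d$-spin model \cite{ABC,CS}. One has $\alpha_2\approx0.237$, $\alpha_3\approx0.207$, $\alpha_4\approx0.190$, and $\alpha_d\sim1/\log d$. As in \cite{BIK}, a zero $a$ of a nonnegative form is \emph{round} if the Hessian at $a$ is positive definite on $a^\perp$.

\begin{theorem}\label{thm:main}
Fix $d\ge2$ and $\eps>0$, and let $\Gamma$ consist of $m$ independent uniform points of $\mathbb{RP}^{n-1}$. The following hold with probability tending to $1$ as $n\to\infty$.
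\begin{itemize}
\item[(i)] If $m\le(\alpha_d-\eps)\frac1n\dim H_{n,2d}$, then some $p\in P_{n,2d}$ has real zero set exactly $\Gamma$, with all zeros round, and
$$\dim P_{n,2d}(\Gamma)=\dim I^{(2)}_{2d}(\Gamma)=\dim H_{n,2d}-nm.$$
\item[(ii)] If $m\ge(\alpha_d+\eps)\frac1n\dim H_{n,2d}$, then $P_{n,2d}(\Gamma)=\{0\}$.
\end{itemize}
\end{theorem}

Generic points impose independent conditions on forms of degree $d$. Hence, in almost the whole range of (i), the dimensional difference is the entire dimension of the face.

\begin{cor}
If $\binom{n+d-1}{d}\le m\le(\alpha_d-\eps)\frac1n\dim H_{n,2d}$, then with probability tending to $1$ the face $P_{n,2d}(\Gamma)$ has codimension $nm$ and contains no nonzero sum of squares.
\end{cor}

By duality we obtain a phase transition in the truncated moment problem.

\begin{cor}\label{cor:moment}
With probability tending to $1$, every positive measure $\mu$ on $\mathbb{RP}^{n-1}$ with support $\Gamma$ has the following property. In case {\rm(i)}, no other positive measure has the same moments of degree $2d$. In case {\rm(ii)}, these moments lie in the interior of the moment cone and do not determine $\mu$.
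\end{cor}

As far as we know, even the order of magnitude of the threshold has not appeared in the literature. Special configurations such as grids give many more zeros (see \cite{dDS}), but they have measure zero. Theorem \ref{thm:main} can be seen as a counterpart, for faces, of Blekherman's comparison of the volumes of the two cones \cite{Ble}, and as an analogue of the Donoho--Tanner transition for random polytopes \cite{DT}. The closest constructions are the dual certificates for random tensors of order three in \cite{LPST,KP}, which reach about $n^{3/2}$ components. Another relative is the ellipsoid fitting threshold, recently established in \cite{MW,CPTX,KS}. It concerns quadratic forms, whose nonnegativity is a spectral condition. No such description is available here.

For (i) we construct a harmonic form $h$ with value $1$ and spherical gradient $0$ on $\Gamma$, and show that $h<1$ elsewhere on the sphere. Certificates of this kind are standard in super-resolution \cite{CF}. We insert the points one at a time and adjust each step so that $h$ is an exact martingale. A Lindeberg argument (compare \cite{Cha}) then compares $h$ with a Gaussian form. For (ii) we build, along the same martingale, a positive measure against which any candidate for $p$ has negative expected integral. This construction borrows from Eldan's stochastic localization \cite{Eld}. Its Gaussian input is a smoothed version of Subag's second moment computation \cite{Sub}.

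Section \ref{sec:prelim} fixes notation and Section \ref{sec:gauss} treats Gaussian forms. The martingale is constructed in Section \ref{sec:mart}, and part (i) is proved in Section \ref{sec:below}. Section \ref{sec:quartic} contains an estimate needed only for quartics. Part (ii) and Corollary \ref{cor:moment} are proved in Section \ref{sec:above}, which ends with some open questions.

\section{Harmonic forms and their jets}\label{sec:prelim}

Put $k=2d$ and $H=H_{n,k}$. We regard forms as functions on the unit sphere, and $\int$ refers to the uniform probability measure. Let $\cH\subset H$ be the space of harmonic forms and $N=\dim\cH$, so that $N\sim\dim H\sim n^k/k!$. Fix $\alpha\in(0,1)$ and set
$$m=\lfloor\alpha N/n\rfloor,\qquad v=\alpha/(1-\alpha).$$
Then $\alpha<\alpha_d$ if and only if $vE_0^2<1$. The points $a_1,\dots,a_m$ are independent and uniform on the sphere. We write $\cF_t=\sigma(a_1,\dots,a_t)$, and $\EE_t$, $\Pr_t$ for conditioning on $\cF_t$.

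Unless stated otherwise, positive constants $c,C$ depend only on $k$ and $\alpha$, and $n$ is large. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$, uniformly in all points and times involved. Put $\ell=e^{\sqrt{\log n}}$. Then $\ell^C=n^{o(1)}$, while $\exp(-\ell^c)$ is negligible.

We give $H$ the inner product $\ip fg=N\int fg$. The symbol $\|\cdot\|$ denotes the resulting norm and also operator norms, while $|\cdot|$ denotes Euclidean and Hilbert--Schmidt norms.

\subsection{Jets}
Let $\nabla_S$ be the spherical gradient, put $\lambda=k(n+k-2)/(n-1)$, and define
\begin{equation}\label{eq:jet}
J_xf=f(x)x+\lambda^{-1/2}\nabla_Sf(x)=\lambda^{-1/2}\nabla f(x)+(1-k\lambda^{-1/2})f(x)x\in\RR^n.
\end{equation}
By $J_x^*$ we always mean the adjoint of $J_x|_\cH$. Rotational invariance and Green's formula give
\begin{equation}\label{eq:frame}
J_xJ_x^*=I,\qquad \int J_xh\cdot J_xf\,dx=\frac nN\ip hf\quad(h\in\cH,\ f\in H).
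\end{equation}
The same computation on the harmonics of lower degree shows that $\|J_x|_{\cH^\perp}\|\le C/n$.

The unit vector $Z_x=J_x^*x$ represents evaluation at $x$ on $\cH$. With $r=x\cdot y$ we have $\ip{Z_x}{Z_y}=K(r)$, where $K$ is the normalized Gegenbauer polynomial. It has the form $K(r)=\sum_{j}c_jn^{-j}r^{k-2j}$ with $c_0=1+O(1/n)$ and $c_j=O(1)$. Let $B_{xy}=J_xJ_y^*$. Differentiating, we find for $u\perp x$ and $u'\perp y$ that
\begin{equation}\label{eq:B}
\begin{gathered}
x\cdot B_{xy}y=K(r),\qquad u\cdot B_{xy}y=\lambda^{-1/2}K'(r)\,u\cdot y,\\
u\cdot B_{xy}u'=\lambda^{-1}\bigl(K'(r)\,u\cdot u'+K''(r)(u\cdot y)(u'\cdot x)\bigr).
\end{gathered}
\end{equation}
Let $\cK_x\in H$ represent evaluation at $x$ on all of $H$. With $\bar r=|r|+n^{-1/2}$, these formulas and their analogues in lower degrees give
\begin{equation}\label{eq:decay}
|J_xZ_y|\le C\bar r^{k-1},\quad\|B_{xy}\|\le C\bar r^{k-2},\quad|B_{xy}|\le C\sqrt n\,\bar r^{k-1},\quad|\ip{\cK_x}{\cK_y}|\le C\bar r^k.
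\end{equation}

\subsection{Moments and tails}
We use hypercontractivity \cite{Jan,MuW} in the following form. If $F$ is a polynomial map of degree at most $j$ from the sphere or from Gaussian space to a Euclidean space, then its $L^q$ norms, $1\le q<\infty$, are equivalent with constants independent of the dimensions, and
\begin{equation}\label{eq:hyper}
\Pr(|F|>s\|F\|_{L^2})\le C_j\exp(-c_js^{2/j}).
\end{equation}
Applied to $\nabla g$, this shows that for uniform $a$
\begin{equation}\label{eq:tail}
\Pr(|J_ag|>s)\le C\exp(-cns^{2/(k-1)})\qquad(g\in\cH,\ \|g\|\le2).
\end{equation}
We also use the matrix Freedman inequality \cite{Tr1}. Suppose that a martingale of $n_1\times n_2$ matrices starts at $0$, has increments of norm at most $R$, and has left and right predictable quadratic variations of norm at most $V$. Then its norm ever exceeds $s$ with probability at most $(n_1+n_2)\exp(-s^2/(2V+Rs))$.

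Boldface denotes the symmetric tensor of a form. For $h\in\cH$, the tensor $\bh$ is traceless and $|\bh|=(1+O(1/n))\|h\|$. In particular, $x\mapsto J_x^*$ is $C$-Lipschitz by \eqref{eq:jet}. Let $\|\bh\|_{(j)}$ be the operator norm of $\bh$ as an $n^j\times n^{k-j}$ matrix. The contraction along $j$ indices satisfies $|\bh\otimes_j\bh|\le\|\bh\|_{(j)}|\bh|$.

The spherical integral of a form of degree $2j$ is $(1+O(1/n))n^{-j}$ times its Gaussian mean. By Wick's formula, the Gaussian mean of a product is a sum of complete contractions, which we call \emph{diagrams}. Diagrams with a loop at a traceless tensor vanish. In a loopless diagram on four tensors of order $k$, if two of the tensors are joined by $j$ edges, then so are the other two.

\section{The Gaussian model}\label{sec:gauss}

Let $G$ be a standard Gaussian vector in $\cH$. Consider first the Gaussian form with covariance $(x\cdot y)^k$. By \cite[Theorem 1]{CS}, applied with a constant order parameter, its maximum divided by $\sqrt n$ converges in $L^1$ to a number that is at most $\frac12\bigl(ka+b+b^{-1}\log(1+b/a)\bigr)$ for all $a,b>0$. Taking $a=b/(w-1)$ and optimizing gives the bound $E_0$. That form is the sum of $(1+O(1/n))G$ and an independent centered form, so
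\begin{equation}\label{eq:GS}
\EE\max G\le(E_0+o(1))\sqrt n.
\end{equation}

For $E>0$ and $0\le\rho<1$, let $\psi_x$ be the density of the Gaussian law on $\RR^n$ with mean $E\sqrt{\rho n}\,x$ and covariance $(1-\rho)I$, relative to the standard one. Put $\phi_\rho(x\cdot y)=\EE[\psi_x(J_xG)\psi_y(J_yG)]$.

\begin{lemma}\label{lem:second}
If $E<E_0$ and $\rho\le\rho_0<1$, then $\phi_\rho(r)(1-r^2)^{(n-3)/2}\le Ce^{-cnr^2}$, where $c,C$ also depend on $E$ and $\rho_0$.
\end{lemma}

Recall that $x\cdot y$ has density at most $C\sqrt n(1-r^2)^{(n-3)/2}$ for independent uniform $x,y$.

\begin{proof}
Let $R$ be the reflection interchanging $x$ and $y$. The cross-covariance $B=B_{xy}R$ of $J_xG$ and $RJ_yG$ is symmetric. Mehler's formula in an eigenbasis of $B$ gives
$$\phi_\rho(r)=\det(I-\rho^2B^2)^{-1/2}\exp\bigl(nE^2\,x\cdot\rho B(I+\rho B)^{-1}x\bigr).$$
Put $s=\sqrt{1-r^2}$. By \eqref{eq:B}, up to $O(1/n)$ in operator norm, $B$ is $r^{k-1}I$ on $\{x,y\}^\perp$ and has the matrix
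$$\begin{pmatrix}r^k&\sqrt k\,r^{k-1}s\\ \sqrt k\,r^{k-1}s&(k-1)r^{k-2}s^2-r^k\end{pmatrix}$$
in the basis $x,(y-rx)/s$. With $z=\rho r^{k-2}$ and $w=(1-r^2z^2)/s^2$ we obtain
$$\frac2n\log\bigl(\phi_\rho(r)s^n\bigr)=-\log w+2E^2g+O(1/n),\qquad g=\frac{r^2z(1-z)}{1-r^2z^2+(k-1)zs^2}.$$
By the inequality of arithmetic and geometric means,
$$(k-1)z\le(k-1)r^{k-2}\le1+r^2+\dots+r^{2k-4}\le w.$$
After clearing denominators, $(k-1)z\le w$ gives
$$2g\le\frac{r^2(1-z^2)}{1-r^2z^2+(k-1)s^2}=\frac{w-1}{w+k-1}\le\frac{\log w}{E_0^2}.$$
Since $w\ge1+r^2$, we get $\phi_\rho s^n\le Ce^{-cnr^2}$. Finally, $\phi_\rho s^{n-3}=(\phi_\rho s^n)^{1-3/n}\phi_\rho^{3/n}$ and $\phi_\rho\le e^{Cn}$.
\end{proof}

Call unit vectors $x_1,\dots,x_L$ \emph{admissible} if $|x_i\cdot x_j|\le n^{-1/3}$ for $i\ne j$. For such a tuple put
\begin{equation}\label{eq:gx}
g_x=Z_x-\sum_iJ_{x_i}^*J_{x_i}Z_x,\qquad u_x=\sum_iK(x\cdot x_i).
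\end{equation}
The next lemma says that prescribing finitely many critical points at the ground state level does not raise the maximum.

\begin{lemma}\label{lem:cond}
For fixed $L$, uniformly over admissible tuples,
$$\EE\max_x\bigl(n^{-1/2}\ip{g_x}G+E_0u_x\bigr)\le E_0+o(1).$$
\end{lemma}

\begin{proof}
By \eqref{eq:decay}, $\sum J_{x_i}^*J_{x_i}$ is within $o(1)$ in norm of the orthogonal projection $U$ onto its range, which has dimension $Ln$. So we may replace the maximum by
$$\mathcal M=\max_x\bigl(n^{-1/2}(G-UG)(x)+E_0u_x\bigr).$$
Any two admissible tuples differ by $o(1)$ after a rotation, so their values of $\EE\mathcal M$ differ by $o(1)$. Moreover, $\mathcal M$ is an $n^{-1/2}$-Lipschitz function of $G$. By Gaussian concentration it suffices to find, for each $\eps>0$, one admissible tuple with $\Pr(\mathcal M\le E_0+(L+2)\eps)\ge e^{-o(n)}$.

Choose $E<E_0$ and $\rho<1$ so that the law defining $\psi_x$ gives mass $1-o(1)$ to the ball of radius $\eps\sqrt n$ about $E_0\sqrt n\,x$. Let $W(x)=\psi_x(J_xG)$ if $J_xG$ lies in this ball, and $W(x)=0$ otherwise. Then $\EE\int W\to1$. By Lemma \ref{lem:second}, $\EE(\int W)^2$ is bounded and $\EE\iint_{|x\cdot y|>n^{-1/3}}W(x)W(y)\to0$. Now apply the Paley--Zygmund inequality and \eqref{eq:GS}. With probability bounded away from zero, we have $\max G\le(E_0+\eps)\sqrt n$ and the integral of $\prod W(x_i)$ over admissible tuples is at least $2^{-L-1}$. Hence, for some admissible tuple,
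$$\EE\Bigl[\prod_iW(x_i)\,;\ \max G\le(E_0+\eps)\sqrt n\Bigr]$$
is bounded away from zero.

Where the integrand is nonzero, $\|n^{-1/2}UG-E_0\sum Z_{x_i}\|\le L\eps+o(1)$, and so $\mathcal M\le E_0+(L+2)\eps$. The variable $\mathcal M$ is independent of $\prod W(x_i)$. The jets $J_{x_i}G$ have joint covariance $I+o(1)$, so on the product of the balls their density is at most $e^{o(n)}$ times the standard one. Thus $\EE\prod W(x_i)\le e^{o(n)}$, and the claim follows.
\end{proof}

\section{An interpolating martingale}\label{sec:mart}

\subsection{The symbolic square is isotropic}
Let $\Pi_t$ be the orthogonal projection onto the space of $f\in\cH$ with $J_{a_i}f=0$ for all $i\le t$. Put $q_t=1-tn/N\ge1-\alpha$ and
$$\cA_t=\{x\mid\|J_{a_s}\Pi_{s-1}J_x^*\|\le n^{-9/10}\text{ for all }s\le t\}.$$
By \eqref{eq:frame}, the mean of $|J_a\Pi_{s-1}J_x^*|^2$ over either $a$ or $x$ is at most $n^2/N\le Cn^{-2}$. By \eqref{eq:hyper}, the complement of $\cA_t$ therefore always has negligible measure, and $\Pr_t(x\notin\cA_{t+1})$ is negligible for $x\in\cA_t$. Let $\cV_L$ be the set of vectors of norm at most $2$ of the form $\sum_{i\le L}J_{x_i}^*z_i$ with $|z_i|\le1$.

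\begin{lemma}\label{lem:iso}
Fix $L$. Outside an event of negligible probability, the following holds for all $t\le m$. We have $a_t\in\cA_{t-1}$, and for all $g,g'\in\cV_L$,
$$|\ip g{\Pi_tg'}-q_t\ip g{g'}|\le CL^{3/2}\delta^{3/5}+\frac\ell n,\qquad\text{where }\delta=\max_{s\le t}|J_{a_s}\Pi_{s-1}g|\,|J_{a_s}\Pi_{s-1}g'|.$$
Here $C$ does not depend on $L$. In particular, for $x,y\in\cA_t$ and $g\in\cV_L$,
\begin{equation}\label{eq:iso}
\|J_x\Pi_tJ_y^*-q_tB_{xy}\|\le2\ell/n,\qquad|J_x\Pi_tg-q_tJ_xg|\le n^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from the remarks above. Let $\eta_t=\sup_{x\in\cA_t}\|J_x\Pi_tJ_x^*-q_tI\|$, and stop when $\eta_t$ first exceeds $(1-\alpha)/2$. Before that time put
$$R_t(a)=\Pi_tJ_a^*(J_a\Pi_tJ_a^*)^{-1}J_a\Pi_t\quad(a\in\cA_t),$$
and let $R_t(a)=0$ in all other cases. Then $\Pi_{t+1}=\Pi_t-R_t(a_{t+1})$ if $a_{t+1}\in\cA_t$. By \eqref{eq:frame}, $\int R_t=\frac n{Nq_t}\Pi_t+O((\eta_t+1/n)/m)$ in operator norm. Up to the stopping time it follows that
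\begin{equation}\label{eq:Pi}
\frac{\Pi_t}{q_t}-I=-\sum_{s<t}\frac{R_s(a_{s+1})-\int R_s}{q_{s+1}}+O\Bigl(\frac1n+\frac1m\sum_{s<t}\eta_s\Bigr).
\end{equation}

Fix $g,g'$ and put $\xi_s=\ip g{R_s(a_{s+1})g'}/q_{s+1}$. Then $|\xi_s|\le C|J_{a_{s+1}}\Pi_sg|\,|J_{a_{s+1}}\Pi_sg'|$, so \eqref{eq:tail} gives $\Pr_s(|\xi_s|>y)\le C\exp(-cny^{1/(k-1)})$. Let $\delta'$ lie between $n^{-8/5}$ and a small constant, and put $\mu=n\delta'^{-5/8}\le n^2$. For $y\le\delta'$ we have $\mu y\le ny^{3/8}\le\frac c2ny^{1/(k-1)}$. Hence
$$\EE_s\bigl[\xi_s^2e^{\mu|\xi_s|};|\xi_s|\le\delta'\bigr]\le C/m^2,$$
and $\EE_s[|\xi_s|;|\xi_s|>\delta']$ is negligible. So a partial sum $Y$ of the $\xi_s$, truncated at $\delta'$ and centered, satisfies $\EE e^{\pm\mu Y}\le e^{C\mu^2/m}\le e^{Cn}$.

The set $\cV_L$ has a $\delta'/C$-net with at most $(C'L/\delta')^{2Ln}$ elements. Take a union bound over pairs in this net, over $t$, and over dyadic $\delta'$. Outside a negligible event, all these sums satisfy $|Y|\le CL\delta'^{5/8}\log(L/\delta')$. Given arbitrary $g,g'$, let $\delta'$ be comparable to a large constant times $\max(\delta,n^{-8/5})$. We may assume that $\delta'$ is small, since otherwise the lemma is trivial. For the nearest net points the truncation is inactive, and \eqref{eq:Pi} yields
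$$|\ip g{\Pi_tg'}-q_t\ip g{g'}|\le CL\delta'^{5/8}\log(L/\delta')+\frac Cm\sum_{s<t}\eta_s.$$
In particular $\eta_t\le C\frac{\log n}n+\frac Cm\sum_{s<t}\eta_s$, so $\eta_t\le C\frac{\log n}n$ by Gronwall's inequality. Thus we never stop, and the last display implies the lemma.
\end{proof}

\subsection{The covariance of one step}
For $f,g\in\cH$ define the $n\times n$ matrices $\varrho(f,g)=n\int J_xf\,(J_xg)^Tdx$ and $\varrho(f)=\varrho(f,f)$. Note that $\tr\varrho(f)=n^2\|f\|^2/N$. Call $h\in\cH$ \emph{$\nu$-flat} if
$$\varrho(h)\preceq\nu I\qquad\text{and}\qquad\|\bh\|_{(j)}\le\ell n^{(k-3)/2}\quad\text{for }2\le j\le k-2.$$

\begin{lemma}\label{lem:cov}
Let $h$ be $\nu$-flat with $\nu\le C$, and put $\zeta(a)=a-J_ah$. Then $|\zeta(a)|\le C$ outside a set of negligible measure. Moreover, there is a symmetric operator $\mathcal R$ on $\cH$ with $|\mathcal R|\le C\ell n^{k/2-1}$ and
$$N\int J_a^*\zeta(a)\otimes J_a^*\zeta(a)\,da\preceq(1+\nu+n^{-1/3})I+\mathcal R.$$
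\end{lemma}

\begin{proof}
Taking the trace of $\varrho(h)$ gives $\int h^2\le C/n$ and $|\bh|^2\le Cn^{k-1}$. By \eqref{eq:jet} and hypercontractivity,
\begin{equation}\label{eq:gradh}
\lambda^{-1}\int\nabla h\,\nabla h^T\preceq\frac{\nu+Cn^{-1/2}}nI,\qquad\text{and hence}\qquad\|\bh\|_{(1)}^2\le Cn^{k-2}.
\end{equation}
A connected diagram in $\int|\nabla h|^4$ is at most $|\bh\otimes_j\bh|^2\le Cn^{2k-3}$ for some $1\le j<k$, and it carries the factor $n^{2-2k}$. So $|\nabla h|^2$ has bounded mean and variance $O(1/n)$. The first claim follows from \eqref{eq:hyper}.

For a unit vector $g\in\cH$ we have $J_ag\cdot\zeta(a)=g-\lambda^{-1}\nabla g\cdot\nabla h+O(1)gh$, evaluated at $a$. Here $N\int g^2h^2\le C/n$. The inequality $(A+B)^2\le(1+n^{-1/2})A^2+2n^{1/2}B^2$ therefore lets us discard the last term. We expand the square of the rest. First, $N\int g^2=1$. Second, every loopless diagram in $\int g\,\nabla g\cdot\nabla h$ is a triangle with $k/2$ edges on each side, so
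$$N\Bigl|\int g\,\nabla g\cdot\nabla h\Bigr|\le Cn^{1-k/2}\|\bh\|_{(k/2)}\le C\ell n^{-1/2}.$$

Third, sort the diagrams in $N\lambda^{-2}\int(\nabla g\cdot\nabla h)^2$ by the number $j\le k-1$ of edges between the two copies of $\mathbf g$. Those with $j=k-1$ add up to
$$(1+O(1/n))\,N\lambda^{-2}\tr\Bigl(\int\nabla g\nabla g^T\int\nabla h\nabla h^T\Bigr)\le\nu+Cn^{-1/2},$$
by \eqref{eq:gradh}. A diagram with $j\le k-2$ is a quadratic form in $\mathbf g$. Its matrix is a rearrangement of $\bh\otimes_j\bh$, tensored with the identity on $j$ indices. The Hilbert--Schmidt norm of this matrix is $n^{j/2}|\bh\otimes_j\bh|$. This is at most $C\ell n^{3(k-2)/2}$ for $j\ge2$ by flatness, and at most $Cn^{k-1}\le Cn^{3(k-2)/2}$ for $j\le1$. These diagrams carry the factor $Nn^{2-2k}\le Cn^{2-k}$, and together they define $\mathcal R$.
\end{proof}

\subsection{The construction}
Put $\gamma_t=(1+n^{-1/20})/(Nq_t^3)$. Then
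\begin{equation}\label{eq:v}
n\sum_{t<m}\gamma_tq_t\longrightarrow\int_0^\alpha\frac{ds}{(1-s)^2}=v.
\end{equation}

\begin{prop}\label{prop:mart}
There are decreasing events $\Omega_t\in\cF_t$, with $1-\Pr(\Omega_m)$ negligible, and a martingale $0=h_0,\dots,h_m$ in $\cH$ with the following properties. The increments $\Delta_t=h_{t+1}-h_t$ satisfy $\|\Delta_t\|\le C$ and vanish off $\Omega_t$. On $\Omega_t$, writing $a=a_{t+1}$:
\begin{itemize}
\item[(a)] $J_{a_i}h_t=a_i$ for $i\le t$, and the conclusion of Lemma \ref{lem:iso} for $L=1$ holds up to time $t$.
\item[(b)] $\EE_t[\Delta_t\otimes\Delta_t]\preceq\gamma_t\Pi_t$.
\item[(c)] For $g\in\cH$ with $\|g\|\le2$ we have $|\ip g{\Delta_t}|\le C|J_a\Pi_tg|+Cn^{-1/3}$. Moreover, $\Pr_t(|\ip g{\Delta_t}|>s)\le C\exp(-cns^{2/3})$, and this probability is negligible for $s=\sqrt{\ell/N}$.
\item[(d)] If $f\in H$ is a random form with $J_{a_i}f=0$ for all $i\le t$, then
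$$\bigl|\EE_t\ip f{\Delta_t}-q_t^{-1}\EE_t[J_af\cdot(a-J_ah_t)]\bigr|\le Cn^{-2/3}(\EE_t\|f\|^2)^{1/2}.$$
\end{itemize}
\end{prop}

\begin{proof}
Put $\nu_t=q_t^{-1}-1+n^{-1/15}q_t^{-2}$. Let $\Omega_t$ be the event that the following hold at all times $s\le t$: the conclusion of Lemma \ref{lem:iso} for $L=1$, the $\nu_s$-flatness of $h_s$, and $a_s\in\cG_{s-1}$, where $\cG_{s-1}$ is defined below.

\emph{One step.} On $\Omega_t$ apply Lemma \ref{lem:cov} to $h_t$. Let $\mathcal X$ be the span of $h_t$ and of the eigenvectors of $\mathcal R$ with eigenvalue above $n^{-1/10}$. Then $\dim\mathcal X\le n^{k-7/4}$. Let $\Pi'$ be the orthogonal projection onto $\im\Pi_t\cap\mathcal X^\perp$. By \eqref{eq:frame}, $\int|J_a(\Pi_t-\Pi')|^2\le Cn^{-3/4}$. So the set
$$\cG_t=\{a\in\cA_t\mid\|J_a(\Pi_t-\Pi')\|\le n^{-1/3},\ |\zeta(a)|\le C\}$$
has negligible complement. For $a\in\cG_t$ we have $J_a\Pi'J_a^*=q_tI+O(n^{-2/3})$, and we put
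$$S_a=\Pi'J_a^*(J_a\Pi'J_a^*)^{-1},\qquad\Delta(a)=S_a\zeta(a)+(I-S_aJ_a)e.$$
For $a\notin\cG_t$ put $\Delta(a)=0$. The vector $e\in\im\Pi'$ does not depend on $a$, and is chosen so that $\int\Delta=0$. This is possible because $\int_{\cG_t}(I-S_aJ_a)=I+o(1)$ on $\im\Pi'$. Set $\Delta_t=\Delta(a_{t+1})$. Since $\Delta(a)\in\im\Pi_t$ and $J_a\Delta(a)=\zeta(a)$ on $\cG_t$, property (a) holds.

\emph{Estimates.} We have $\int\Pi'J_a^*\zeta(a)\,da=-\frac nN\Pi'h_t=0$. By \eqref{eq:frame}, $\|\int J_a^*b(a)\,da\|\le\sqrt{n/N}\,\|b\|_{L^2}$ for every vector field $b$. Therefore $\|e\|\le Cn^{-1/6}N^{-1/2}$, and on $\cG_t$
\begin{equation}\label{eq:Delta}
\Delta(a)=q_t^{-1}\Pi'J_a^*\zeta(a)+\Pi'J_a^*b(a)+e,\qquad|b(a)|\le Cn^{-2/3}.
\end{equation}
The second moment operator of the last two terms is at most $Cn^{-1/3}N^{-1}\Pi'$. By Lemma \ref{lem:cov} and the choice of $\mathcal X$,
\begin{equation}\label{eq:covD}
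\EE_t[\Delta_t\otimes\Delta_t]\preceq\frac{1+\nu_t+Cn^{-1/10}}{Nq_t^2}\,\Pi_t,
\end{equation}
which gives (b). The first two bounds in (c) follow from \eqref{eq:Delta} and \eqref{eq:tail}. The third follows from \eqref{eq:hyper}, applied to the polynomials $J_a\Pi'g\cdot\zeta(a)$ and $J_a\Pi'g$.

For (d), let $Q$ project onto the orthogonal complement of $\im\Pi'$ in $\{f\in H\mid J_{a_i}f=0\text{ for }i\le t\}$. Its rank is at most $\dim\mathcal X+\dim\cH^\perp\le Cn^{k-7/4}$. By Lemma \ref{lem:cov},
$$\int\|QJ_a^*\zeta(a)\|^2da\le N^{-1}(C\tr Q+|Q||\mathcal R|)\le Cn^{-7/4}.$$
Since $\|J_a|_{\cH^\perp}\|\le C/n$, we have $J_af\cdot\zeta=\ip f{\Pi'J_a^*\zeta}+\ip f{QJ_a^*\zeta}+O(\|f\||\zeta|/n)$. Now (d) follows from \eqref{eq:Delta} and the Cauchy--Schwarz inequality.

\emph{Flatness persists.} Let $2\le j\le k-2$. As an $n^j\times n^{k-j}$ matrix, $\bh_t$ has bounded increments and quadratic variations of norm at most $Cmn^{k-2}/N\le Cn^{k-3}$. Freedman's inequality gives the required bound outside a negligible event.

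Next, $\varrho(h_{t+1})-\varrho(h_t)=\varrho(h_t,\Delta_t)+\varrho(\Delta_t,h_t)+\varrho(\Delta_t)$. By \eqref{eq:covD} and \eqref{eq:iso}, its conditional mean is
$$\EE_t\varrho(\Delta_t)\preceq\frac n{Nq_t}(1+\nu_t+Cn^{-1/10})I\preceq(\nu_{t+1}-\nu_t)I.$$
We have $\|\varrho(\Delta_t)\|\le Cn^{-2}$, and $\|\varrho(h_t,f)\|\le CnN^{-1/2}\|f\|$ for all $f$ on $\Omega_t$. By (b), each bilinear value of $\varrho(h_t,\Delta_t)$ on unit vectors has conditional variance at most $Cn^2/N^2$. Thus the martingale part of $\varrho(h_t)$ has increments $O(1/n)$ and quadratic variation $O(n^{-2})$. Outside a negligible event its norm stays below $\ell/n<\nu_0$, and then $\varrho(h_t)\preceq\nu_tI$.
\end{proof}

\section{Dimension of faces below the threshold}\label{sec:below}

In this section $\kappa=E_0\sqrt v<1$ and $h=h_m$.

\begin{prop}\label{prop:sup}
For every small $\eps>0$, with probability tending to $1$ we have $\max|h|\le2$ and
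$$h(x)\le\kappa+(1-\kappa)\max_i(x\cdot a_i)^2+C\eps\qquad\text{for all unit vectors }x.$$
\end{prop}

\begin{proof}
Let $\cN$ be an $\eps$-net of the sphere with at most $(3/\eps)^n$ points. Put $\beta=\eps^{-1}\log(3/\eps)$ and $\eta=\eps/\beta$. Let $\delta>0$ be a constant, small in terms of $\eps$. With probability tending to $1$, the tuple $(a_1,\dots,a_m)$ is admissible. In that case each set $\Lambda(x)=\{i\mid|x\cdot a_i|>\delta\}$ has at most $L=\lceil2/\delta^2\rceil$ elements.

Fix a set $\Lambda$ of at most $L$ indices and condition on an admissible tuple $(a_i)_{i\in\Lambda}$. Define $g_x\in\cV_{L+1}$ and $u_x$ from this tuple by \eqref{eq:gx}. By Proposition \ref{prop:mart}(a), on $\Omega_m$,
\begin{equation}\label{eq:split}
h(x)=u_x+\sum_{t<m}\ip{g_x}{\Delta_t}.
\end{equation}
Let $\Omega_t'\subset\Omega_t$ be the event that, in addition, the conclusion of Lemma \ref{lem:iso} for $L+1$ holds up to time $t$, and the points $a_s$ with $s\le t$ or $s\in\Lambda$ are admissible. Let $\cN_t$ consist of those $x\in\cN$ with $|x\cdot a_s|\le\delta$ for all $s\le t$ outside $\Lambda$.

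On $\Omega_t'$, let $x,y\in\cN_t$ and $s\le t$. By \eqref{eq:iso} and \eqref{eq:decay}, $|J_{a_s}\Pi_{s-1}g_x|\le|J_{a_s}g_x|+o(1)\le C\delta^3$, and the bound is $o(1)$ if $s\in\Lambda$. Hence $|\ip{g_x}{\Delta_{s-1}}|\le\delta$, and this too is $o(1)$ if $s\in\Lambda$. Lemma \ref{lem:iso} now gives
\begin{equation}\label{eq:covclose}
|\ip{g_x}{\Pi_tg_y}-q_t\ip{g_x}{g_y}|\le C\delta^{-3}\delta^{18/5}=C\delta^{3/5}.
\end{equation}

Let $G_s$ be independent centered Gaussian vectors in $\cH$ with covariance $\gamma_sq_sI$. Write $\sum'$ for sums over $s<m$ with $s+1\notin\Lambda$, and put
$$Y_t(x)=\Bigl\langle g_x,\sideset{}{'}\sum_{s<t}\Delta_s+\sideset{}{'}\sum_{s\ge t}G_s\Bigr\rangle-\kappa(1-u_x),\qquad\Phi_t=\EE\Bigl[\mathbf 1_{\Omega_t'}\Bigl(\sum_{x\in\cN_t}e^{\beta nY_t(x)}\Bigr)^\eta\Bigr].$$
By \eqref{eq:v} and Lemma \ref{lem:cond}, $\EE\max Y_0\le o(1)$. Gaussian concentration gives $\Phi_0\le e^{C\eps^2n}$.

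If $t+1\in\Lambda$, then $\Phi_{t+1}\le\Phi_t$. Otherwise, condition on $\cF_t$ and on the $G_s$ with $s>t$, assuming that $\Omega_t'$ holds and $\cN_t\neq\emptyset$. Let $\mu$ be the probability measure on $\cN_t$ proportional to $\exp(\beta n(Y_t(x)-\ip{g_x}{G_t}))$. We must compare the means of $\mu(e^\xi)^\eta$ for
$$\xi_x=\beta n\ip{g_x}{\Delta_t}\mathbf 1_{|\ip{g_x}{\Delta_t}|\le\delta}\qquad\text{and}\qquad\xi_x=\beta n\ip{g_x}{G_t}.$$
The truncation is allowed because it is inactive for $x\in\cN_{t+1}$ on $\Omega'_{t+1}$. Taylor's formula and H\"older's inequality give
$$\mu(e^\xi)^\eta=1+\eta\mu(\xi)+\frac\eta2\bigl(\mu(\xi^2)-(1-\eta)\mu(\xi)^2\bigr)+O\bigl(\mu(|\xi|^3e^{3|\xi|})\bigr).$$
For small $\delta$ we have $3\beta s\le\frac c2s^{2/3}$ whenever $s\le\delta$. So by Proposition \ref{prop:mart}(c), the range $|\ip{g_x}{\Delta_t}|>n^{-5/4}$ contributes negligibly to every term. Thus in both cases the linear term has negligible mean, and the remainder has mean $o(n/m)$. The quadratic term is a positive semidefinite form in $\xi$. By Proposition \ref{prop:mart}(b) and \eqref{eq:covclose}, its mean in the first case exceeds its mean in the second by at most $C\beta^2\delta^{3/5}n/m$. For small $\delta$ we conclude that $\Phi_{t+1}\le e^{\eps^2n/m}\Phi_t$.

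Hence $\Phi_m\le e^{C\eps^2n}$. By Markov's inequality, $\max_{\cN_m}Y_m\le C\eps$ on $\Omega_m'$, outside an event of probability $e^{-\eps^2n}$. The same argument applies to $-\Delta_t$. There are only polynomially many sets $\Lambda$, so we may take $\Lambda=\Lambda(x)$ for each $x$. By \eqref{eq:split}, with probability tending to $1$,
$$|h(x)-u_x|\le\kappa(1-u_x)+C\eps\qquad\text{for all }x\in\cN.$$
Here $-o(1)\le u_x\le\max_i(x\cdot a_i)^2+o(1)$, since $k\ge4$ and $\sum_{i\in\Lambda}(x\cdot a_i)^2\le1+o(1)$. By Bernstein's inequality on great circles, $h$ is Lipschitz with constant $k\max|h|$ for the geodesic distance. This gives $\max|h|\le2$ and extends the upper bound from $\cN$ to the sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
First let $m=\lfloor\alpha N/n\rfloor$ with $\alpha<\alpha_d$, and put $p=|x|^{k}-h$. Apply Proposition \ref{prop:sup} with error parameter $\theta_0^3$, where $\theta_0$ is a small constant. Let $\varphi(\theta)$ be the restriction of $p$ to a great circle starting at $a_i$. Then $\varphi(0)=\varphi'(0)=0$ and $|\varphi'''|\le C$. By admissibility, $\varphi(\theta_0)\ge(1-\kappa)\sin^2\theta_0-C\theta_0^3$. Hence $\varphi''(0)\ge2(1-\kappa)-C\theta_0$. So the zero $a_i$ is round, and $\varphi>0$ on $(0,\theta_0]$. At angle at least $\theta_0$ from all $\pm a_i$ we have $p\ge(1-\kappa)\sin^2\theta_0-C\theta_0^3>0$. Thus $p$ is as required.

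For smaller $m$, extend $\Gamma$ to $\lfloor\alpha N/n\rfloor$ points in two independent ways and add the two resulting forms.

The conditions $J_{a_i}f=0$ are independent, because each $J_{a_{t+1}}\Pi_tJ_{a_{t+1}}^*$ is invertible by \eqref{eq:iso}. So $I^{(2)}_{2d}(\Gamma)$ has codimension $nm$. Since $p$ is round on $\Gamma$ and positive elsewhere, $p+f\ge0$ for all small $f\in I^{(2)}_{2d}(\Gamma)$, as in \cite[Section 2.1]{BIK}. The dimension formula follows.
\end{proof}

\section{The case $2d=4$}\label{sec:quartic}

By hypercontractivity, a nonnegative form with $\int p=1$ satisfies $\|p-1\|_{L^2}\le C$. This will suffice for $k\ge6$. For quartics we need a small improvement, which comes from the Hessians at the zeros.

\begin{lemma}\label{lem:quartic}
Let $k=4$. With probability tending to $1$, every nonnegative quartic $p$ with $\int p=1$ that vanishes at $a_1,\dots,a_m$ satisfies $\|p-1\|_{L^2}\le n^{-1/70}$.
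\end{lemma}

\begin{proof}
Rescale the $a_i$ to independent standard Gaussian vectors $\xi_i$. In this proof $\EE$ refers to a further such vector $\xi$. We normalize so that $\EE p=1$. Integrating out the radius shows that it is enough to prove $\Var p\le n^{-1/35}$.

Consider the sets $\{q<0\}$ with $q$ a quadratic form, and $\{f^2>1\}$ with $f$ a polynomial of degree at most $3$ in $\lfloor\sqrt n\rfloor$ linear forms. They are defined by inequalities of bounded degree in $O(n^2)$ parameters, so they have VC dimension $O(n^2)$ \cite{GJ}. Since $m\ge cn^3$, their empirical measures are uniformly within $o(1)$ of their Gaussian measures, with probability tending to $1$. By equivalence of moments, this implies:
\begin{itemize}
\item[(A)] If $q(\xi_i)\ge0$ for all $i$, then $(\Var q)^{1/2}\le C\,\EE q$.
\item[(B)] $\EE f^2\le\frac Cm\sum f(\xi_i)^2$ for all $f$ as above.
\end{itemize}
The vector of normalized Hermite polynomials of degree at most $3$ has squared length at most $Cn^3$ when $|\xi|^2\le2n$. So the matrix Chernoff inequality \cite{Tr2} gives, with probability tending to $1$:
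\begin{itemize}
\item[(C)] $\frac1m\sum f(\xi_i)^2\le\ell\,\EE f^2$ for every polynomial $f$ of degree at most $3$.
\end{itemize}

Write $\bp(X)$ for the contraction of $\bp$ with a vector or symmetric matrix $X$, and put $A=\bp(I)$. Then $\tr A=1/3$, and $|\bp|\le C$ by hypercontractivity. The Hessian of $p$ is positive semidefinite at each $\xi_i$. Applying (A) to the quadratic form $\bp(X)$ gives
\begin{equation}\label{eq:psd}
|\bp(X)|\le C\tr(AX)\qquad\text{for all }X\succeq0.
\end{equation}
In particular $A\succeq0$. Let $F$ be spanned by the top $\lfloor\sqrt n\rfloor$ eigenvectors of $A+\bp\otimes_3\bp$. This matrix is positive semidefinite with bounded trace, so it is at most $Cn^{-1/2}$ on $F^\perp$. Hence $|\bp(z)|\le Cn^{-1/4}|z|$ for $z\in F^\perp$, and the compression of $A$ to $F^\perp$ has Hilbert--Schmidt norm at most $Cn^{-1/4}$. We claim that
\begin{equation}\label{eq:mixed}
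|\bp(X)|\le Cn^{-1/8}|X|\qquad\text{if the $F\times F$ block of $X$ is zero.}
\end{equation}
For the $F^\perp\times F^\perp$ block, apply \eqref{eq:psd} to its positive and negative parts. By singular value decomposition, the mixed part is $X_+-X_-$, where $X_\pm=\frac12\sum\sigma_i(se_i\pm z_i/s)^{\otimes2}$ with orthonormal $e_i\in F$ and $z_i\in F^\perp$. Apply \eqref{eq:psd} to $X_\pm$ with $s^2=n^{-1/8}$.

Let $T_2,T_3,T_4$ be the restrictions to $F^\perp$ of $\bp(\xi\xi^T-I)$, $\bp(\xi)$ and $\bp$, viewed as matrices with one row index. Then $\EE\tr(T_jT_j^T)^2$ is a sum of loopless diagrams on four copies of $\bp$. Each contains a $4$-cycle of edges whose indices lie in $F^\perp$. Since the vertices have degree $4$, two opposite sides of this cycle have total multiplicity at most $2$. Contracting these two sides first, and using \eqref{eq:mixed} or the bound on $|\bp(z)|$, bounds the diagram by $Cn^{-1/4}$. So $\EE\|T_j\|\le Cn^{-1/16}$.

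Let $\nabla'p$ be the component of $\nabla p$ in $F^\perp$, and let $z$ be its direction at $\xi$. For $s=n^{1/64}$,
$$0\le p(\xi-sz)\le p(\xi)-s|\nabla'p(\xi)|+Cs^4\Bigl(n^{-1/2}+\sum_j\|T_j\|\Bigr).$$
Hence $\EE|\nabla'p|\le Cn^{-1/64}$. Let $\bar p$ be the Gaussian average of $p$ along $F^\perp$. By hypercontractivity and the Poincar\'e inequality, $\EE(p-\bar p)^2\le Cn^{-1/32}$. Finally, $\nabla p(\xi_i)=0$, so (B) and (C) give
$$\Var\bar p\le\EE|\nabla\bar p|^2\le\frac Cm\sum_i|\nabla(p-\bar p)(\xi_i)|^2\le C\ell\,\EE|\nabla(p-\bar p)|^2\le C\ell n^{-1/32}.$$
The last step uses $\EE|\nabla f|^2\le4\EE f^2$ for $\deg f\le4$.
\end{proof}

\section{Vanishing of faces above the threshold}\label{sec:above}

In this section $vE_0^2>1$. Fix $E<E_0$ and $\rho_0<1$ with $E\sqrt{\rho_0v}>1$. Constants may depend on these choices.

Let $p$ be the form of least norm among the nonnegative forms with integral $1$ that vanish at $a_1,\dots,a_m$. Put $p=0$ if there is no such form, or if $k=4$ and the conclusion of Lemma \ref{lem:quartic} fails. We must show that $\pi=\EE\int p$ tends to $0$. We always have
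$$\|p-\textstyle\int p\|_{L^2}\le\sigma,\qquad\text{where }\sigma=n^{-1/70}\text{ if }k=4,\quad\sigma=C\text{ if }k\ge6.$$
Put $p_t=\EE_tp$ and $f_t=p_{t+1}-p_t$. Then $J_{a_i}p_t=0$ for $i\le t$, and $\sum\EE\|f_t\|^2\le CN$.

\begin{lemma}\label{lem:pair}
We have $\frac nN\sum_t\EE\ip{f_t}{\Delta_t}=-\pi v+o(1)$.
\end{lemma}

\begin{proof}
Put $y_t=\pi-\frac nN\EE\ip{p_t}{h_t}$, so that $y_{t+1}-y_t=-\frac nN\EE\ip{f_t}{\Delta_t}$. For $a=a_{t+1}$ we have $J_af_t=-J_ap_t$. By \eqref{eq:frame}, $\EE[J_af_t\cdot(a-J_ah_t)]=-y_t$. Proposition \ref{prop:mart}(d) now gives $y_{t+1}=(1+\frac n{Nq_t})y_t$, up to errors whose absolute values sum to at most $C\frac nNn^{-2/3}\sqrt{mN}\le Cn^{-1/6}$. Hence $y_m=\pi/(1-\alpha)+o(1)$.
\end{proof}

\subsection{A random positive measure}
On $\Omega_t$, add to $\Delta_t$ a conditionally independent centered Gaussian vector so that the sum $\hat\Delta_t$ has conditional covariance exactly $\gamma_t\Pi_t$. Off $\Omega_t$ put $\hat\Delta_t=0$. We include the auxiliary randomness in the filtration, which does not change $p_t$. Put
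$$\tau_t=n\gamma_tq_t,\qquad s_t=\sum_{i<t}\tau_i,\qquad T=s_m/\rho_0,\qquad b=E/\sqrt T.$$
By \eqref{eq:v}, $s_m\to v$ and $bv\to E\sqrt{\rho_0v}>1$.

For each unit vector $x$ we define a weight $W_t(x)\ge0$ and a vector $V_t(x)=W_t(x)\theta_t(x)$, starting from $W_0=1$ and $\theta_0=bx$. Given the values at time $t$, put $X=J_x\hat\Delta_t$ and
\begin{equation}\label{eq:update}
W^+=W(1+n\,\theta\cdot X),\qquad V^+=W^+\theta-\frac{WX}{T-s_t},\qquad\theta^+=V^+/W^+.
\end{equation}
We \emph{accept} these as the values at time $t+1$ if
\begin{equation}\label{eq:accept}
|X|\le\ell\sqrt{n/N},\qquad x\in\cA_{t+1},\qquad\Omega_{t+1}\text{ holds},\qquad|\theta^+|\le\ell^2.
\end{equation}
Otherwise $W$, $V$ and $\theta$ are zero from time $t+1$ on. The first condition forces $n\,\theta\cdot X=o(1)$. By Proposition \ref{prop:mart}(c) it fails with negligible conditional probability. Note that $W^+-W$ and $V^+-V$ are linear in $\hat\Delta_t$.

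Below, primes denote values at a second point $y$. Let $\omega_t$ be the largest absolute value of the four products $x\cdot y$, $x\cdot\theta_t'$, $\theta_t\cdot y$ and $\theta_t\cdot\theta_t'$.

\begin{lemma}\label{lem:overlap}
For all $t\le m$ we have $\EE\iint W_tW_t'\,e^{\sqrt n\,\omega_t}\,dx\,dy\le\exp(\ell^C)$.
\end{lemma}

\begin{proof}
Fix $x,y$ and a final time $t_*$, and put $s_*=s_{t_*}$. It suffices to replace $\omega_{t_*}$ by one of the four products with a fixed sign, which we call $\omega$.

\emph{A continuous model.} Let $(Y_s,Y_s')$ be a Brownian motion in $\RR^{2n}$ with covariance $sD/n$, where $D=\left(\begin{smallmatrix}I&B_{xy}\\B_{yx}&I\end{smallmatrix}\right)$. Put
\begin{equation}\label{eq:model}
\theta=\frac{E\sqrt T\,x-Y_s}{T-s},\qquad W=\Bigl(1-\frac sT\Bigr)^{-n/2}\exp\Bigl(\frac n2\bigl(E^2-(T-s)|\theta|^2\bigr)\Bigr),
\end{equation}
and similarly at $y$. By It\^o's formula, $dW=nW\theta\cdot dY$ and $d(W\theta)=\theta\,dW-W\,dY/(T-s)$. So \eqref{eq:update} is the Euler scheme of this driftless system.

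Let $\Phi_s$ be the expected value of $WW'e^{\sqrt n\omega}$ at time $s_*$, as a function of the state of the system at time $s$. Write $\Theta=(\theta,\theta')$. The process $(T-s)\Theta$ is a Brownian motion. By \eqref{eq:model}, computing $\Phi_s$ therefore amounts to a Gaussian integral of the exponential of a concave quadratic function. The result is
$$\Phi_s=WW'\exp(nQ_s(\Theta)),$$
where $Q_s$ is a quadratic polynomial. Its constant term, linear part and matrix are bounded by $C$ (the matrix in operator norm), together with their first two derivatives in $s$. This holds because $0\preceq D\preceq2I$ and $T-s_*\ge c$.

\emph{The initial value.} In \eqref{eq:model} we have $W=\psi_x(\sqrt{n/s}\,Y_s)$ with $\rho=s/T\le\rho_0$. So $\EE WW'=\phi_\rho(r)$, where $r=x\cdot y$. Under the law tilted by $WW'$, the vector $\Theta$ at time $s$ is Gaussian, with mean and covariance
$$E\sqrt T\,\bigl((T-s)I+sD\bigr)^{-1}(x,y)\qquad\text{and}\qquad\frac s{n(T-s)}D\bigl((T-s)I+sD\bigr)^{-1}.$$
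Since $\|D-I\|\le C\bar r$ by \eqref{eq:decay}, the tilted mean of $\omega$ is $O(\bar r)$. After centering, $\sqrt n\,\omega$ is a quadratic polynomial in $2n$ standard Gaussian variables, with bounded linear part and with matrix of norm $O(n^{-1/2})$. Its exponential therefore has bounded mean. Thus $\Phi_0\le C\phi_{s_*/T}(r)e^{C\sqrt n|r|}$, and $\iint\Phi_0\le C$ by Lemma \ref{lem:second}.

\emph{One step of the scheme.} Let $t<t_*$, $s=s_t$ and $\tau=\tau_t$, and suppose that $W_tW_t'>0$. Put $\chi=n\,\theta\cdot X$, so that $\theta^+=\theta-X/((T-s)(1+\chi))$. The update multiplies $\Phi$ by $e^f$, where
$$f=\log(1+\chi)+\log(1+\chi')+n\bigl(Q_{s+\tau}(\Theta^+)-Q_s(\Theta)\bigr).$$
If both updates are accepted, then $|f|\le1$. So we may ignore events of negligible conditional probability. Put $\eta=n/\sqrt N$, and note that $n\tau\le C\eta^2$. By Proposition \ref{prop:mart}(c), outside such an event the four linear forms $\chi$, $\chi'$, $n\nabla_\theta Q_s\cdot X$ and $n\nabla_{\theta'}Q_s\cdot X'$ are $O(\ell^C\eta)$, and so are $\sqrt n|X|$ and $\sqrt n|X'|$. Hence
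$$e^f=1+f_1+f_2+n\tau\,\partial_sQ_s+O(\ell^C\eta^3).$$
Here $f_1$ is linear in $(X,X')$, and $f_2$ is a bounded combination of products of the four linear forms and of $n\nabla^2Q_s$ evaluated on $(X,X')$. So $f_2$ is a quadratic form of trace norm at most $\ell^Cn^2$.

By Kolmogorov's backward equation, $f_2+n\tau\partial_sQ_s$ would have mean zero if $(X,X')$ had covariance $\tau D/n$. By \eqref{eq:iso}, the true covariance differs from this by $O(\tau\ell/n^2)$ in operator norm. Rejection replaces $\Phi$ by $0$. Therefore the step multiplies the expectation of $\Phi$ by at most $1+\ell^C(\tau+\eta^3)\le1+\ell^C/m$, where we used $m\eta^3\le n^2/\sqrt N\le C$. Multiplying over at most $m$ steps proves the lemma.
\end{proof}

Put $\overline W_t=\int W_t$, and define $M_t\colon\cH\to H$ by $M_t=\int\cK_x\otimes J_x^*V_t(x)\,dx$. Then $M_0$ is $b/N$ times the inclusion.

\begin{lemma}\label{lem:M}
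The expected rejected mass $\sum_t\EE\int(|W^+|+|V^+|)\mathbf 1_{\rm rejected}$ is negligible, and $\EE|\overline W_m-1|\to0$. Moreover $M_t=M_0+M_t'+M_t''$ with $\cF_t$-measurable terms, where $\EE|M_t'|^2\le\ell^Cn^{1-3k/2}$ and $\EE|M_t''|$ is negligible.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:overlap}, the pairs with $\omega_t>2\ell^Cn^{-1/2}$ have negligible expected mass for the weight $W_tW_t'$. For all other pairs, \eqref{eq:B} and \eqref{eq:decay} give
\begin{equation}\label{eq:bulk}
|\theta\cdot B_{xy}\theta'|+|\ip{\cK_x}{\cK_y}|\le\ell^Cn^{-k/2},\qquad|B_{xy}|^2\le\ell^Cn^{2-k}.
\end{equation}
The covariance of $\hat\Delta_t$ is at most $CI/N$. So the martingale differences $\delta_t=\int(W^+-W)$ satisfy
\begin{equation}\label{eq:mass}
\EE\delta_t^2\le\frac{Cn^2}N\EE\iint WW'\,\theta\cdot B_{xy}\theta'\le\frac{\ell^Cn^{1-k/2}}m\bigl(\EE\overline W_t^2+1\bigr).
\end{equation}
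A rejection increases the weight only if $W^+<0$, and then the first condition in \eqref{eq:accept} has failed. By Minkowski's inequality, the resulting increase of the total mass has $L^2$ norm at most a negligible multiple of $(\EE\overline W_t^2)^{1/2}$. So $\overline W_t$ lies between $0$ and $1+\sum_{i<t}\delta_i$ plus these increases. Induction with \eqref{eq:mass} gives $\EE\overline W_t^2\le4$.

The first two conditions in \eqref{eq:accept} fail with negligible conditional probability, so they reject negligible mass. The same holds for the third, by the Cauchy--Schwarz inequality and the bound just proved. For the fourth, put $F(\theta)=\exp\sqrt{1+|\theta|^2/\ell^2}$. When the first condition holds, $|\theta^+-\theta|\le C\ell/\sqrt m$, and Taylor's formula gives
$$W^+F(\theta^+)\le(1+C/m)W^+F(\theta)-W\,\nabla F(\theta)\cdot X/(T-s_t).$$
By induction, the expectation of the left side on that event is at most $C$. Since $F(\theta^+)\ge e^\ell$ when $|\theta^+|>\ell^2$, this rejected mass is negligible too. Now \eqref{eq:mass} gives $\EE|\overline W_m-1|\to0$.

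Let $M_t'$ be the sum of the martingale differences $\int\cK_x\otimes J_x^*(V^+-V)$, and let $M_t''$ collect the rejections. By \eqref{eq:update} and \eqref{eq:bulk}, each difference has expected squared norm at most
$$\frac CN\,\EE\iint WW'\ip{\cK_x}{\cK_y}\bigl(n^2(\theta\cdot B_{xy}\theta')^2+|B_{xy}|^2\bigr)\le\frac{\ell^Cn^{2-3k/2}}N.$$
There are at most $N/n$ of them.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Faces shrink when points are added, so we may assume that $m=\lfloor\alpha N/n\rfloor$ with $\alpha_d<\alpha<1$. Write $g^\circ=g-\int g$ for $g\in H$. We have $\int W_0p_0^\circ=0$, and all $p_t$ are bounded by $C\sqrt N$. Both $f_t^\circ$ and $W^+-W$ have conditional mean zero. Hence, up to a negligible error,
$$\EE\int W_mp^\circ=\sum_t\EE\int(W^+-W)f_t^\circ=n\sum_t\EE\ip{f_t^\circ}{M_t\hat\Delta_t}.$$
By Lemma \ref{lem:pair}, the term $M_0$ contributes $-b\pi v+o(1)$. The term $M_t''$ contributes negligibly. We have $\sum\EE\|f_t^\circ\|^2\le N\sigma^2$ and $\EE\|M_t'\hat\Delta_t\|^2\le\frac CN\EE|M_t'|^2$. So $M_t'$ contributes at most
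$$Cn\sigma\sqrt m\,\ell^Cn^{1/2-3k/4}\le\sigma\ell^Cn^{1-k/4},$$
which tends to $0$ both for $k=4$ and for $k\ge6$. Finally, $\EE[\overline W_m\int p]=\pi+o(1)$. Since $W_m$ and $p$ are nonnegative,
$$0\le\EE\int W_mp=\pi\bigl(1-E\sqrt{\rho_0v}\bigr)+o(1).$$
As $E\sqrt{\rho_0v}>1$, this forces $\pi\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moment}]
In case (i), a measure with the same moments as $\mu$ integrates the form $p$ of Theorem \ref{thm:main} to zero, so it is supported on $\Gamma$. Evaluations at the points of $\Gamma$ are independent, so it equals $\mu$. In case (ii), $\mu$ is strictly positive on $P_{n,2d}\setminus\{0\}$. It therefore lies in the interior of the dual cone, which is the moment cone. Subtracting a small multiple of evaluation at any point outside $\Gamma$ leaves a moment functional. This gives another representing measure.
\end{proof}

Our estimates require $d$ to be fixed and $n$ to be large, and they do not describe the transition itself. We close with two questions.

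\begin{question}
\begin{itemize}
\item[(i)] For fixed $n\ge3$ and $d\to\infty$, is there a sharp threshold, and is it asymptotically larger than $\binom{n+d-1}{d}$?
\item[(ii)] When random points are added one at a time, does the dimension of $P_{n,2d}(\Gamma)$ fall from $\dim H_{n,2d}-n|\Gamma|$ to zero in a single step? How much does the time of this collapse fluctuate?
\end{itemize}
\end{question}

\end{document}
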